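\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}}
\newcommand{\n}{\mathbf{n}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\lcm}{lcm}

\title[Real blow-ups and conjugation quotients]{Real blow-ups, conjugation quotients, and applications to exotic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

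\begin{document}

\begin{abstract}
Given a simply connected real algebraic surface with real points, its quotient by complex conjugation is a smooth simply connected four-manifold. A question going back to Donaldson and Akbulut asks whether the smooth structure of this quotient is always standard. We show that it is not. Using real blow-ups of cyclic quotient singularities, we realize every smooth surface in $\CP^3$, with its orientation reversed, as such a quotient. In particular, the quotient can be an irreducible exotic copy of $44\,\CP^2\#9\,\CPb^2$. We then show that arbitrarily many smooth structures on a single topological manifold can arise in this way. For real symplectic manifolds we obtain infinitely many, and no real blow-up makes these quotients completely decomposable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An anti-holomorphic involution of a complex surface has a fixed set and an orbit space. The first is the classical subject of real algebraic geometry. The second is a closed oriented smooth four-manifold, which is simply connected if the surface is simply connected and the involution has a fixed point. Kuiper \cite{Kuiper} and Massey \cite{Massey} showed that the quotient of $\CP^2$ is $S^4$. The quotients of quadrics and cubics were studied by Letizia \cite{Letizia}, those of $K3$ surfaces by Donaldson \cite{Donaldson}, those of certain Dolgachev surfaces by Finashin, Kreck and Viro \cite{FKV}, and those of a family of double planes by Akbulut \cite{Akbulut1}. Finashin \cite{Finashin1,Finashin2} treated further double planes, as well as rational and Enriques surfaces. In these cases the simply connected quotients were found to be completely decomposable, that is, to be connected sums of copies of $\CP^2$, $\CPb^2$ and $S^2\times S^2$.

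These results led to the problem of whether the quotient of a simply connected real algebraic surface with real points is always a standard manifold. See \cite{Donaldson,Akbulut1,Akbulut2}, \cite[Problem 4.104]{Kirby}, and the survey of Degtyarev and Kharlamov \cite[\S3.2]{DK}. Finashin and Shustin \cite{FS} found simply connected spin quotients of non-zero signature, so the $K3$ surface has to be added to the list of building blocks. Their obstruction is the intersection form, and it leaves open whether a quotient can be exotic. The evidence from gauge theory has taken the form of vanishing theorems, beginning with that of Wang \cite{Wang} for free involutions. Jo and Tagliente \cite{JT} recently constructed exotic copies of anti-holomorphic involutions on surfaces of general type, but their copies are not anti-symplectic and all have the same quotient. To our knowledge, no exotic simply connected conjugation quotient of an algebraic surface was known.

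In this paper we answer the question in the negative. As in Rieser's real blow-up \cite{Rieser}, a blow-up can be carried out in a local model on which conjugation acts, so that the real structure survives and the change in topology can be read off from the model. In \cite{Rieser} this is used to follow the fixed Lagrangian. We divide the same model by a cyclic group and follow the orbit space, which does not change. This allows us to work with singular real surfaces, whose quotients are easier to prescribe. The singular points are also what makes the blown-up surface simply connected.

The singular surfaces come from two known constructions. First, for a curve $C$, exchanging the factors of $C\times\overline{C}$ is anti-holomorphic, and the quotient is the symmetric square of $C$ with the opposite orientation. For $C=\CP^1$ this is one of the quadrics in \cite{Letizia}. Second, complete intersections of Fermat type are abelian covers of the plane branched along lines, as in Hirzebruch \cite{Hirzebruch}, and when the lines are tangent to a conic they are quotients of a product of curves, as in Terasoma \cite{Terasoma}. We conjugate one factor of this local product structure. The main observation is that all the resulting singular points are real, and of exactly the type that the real blow-up removes.

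\subsection{Setting and Notation}\label{subsec:setting}

We write $\overline{Y}$ for $Y$ with the opposite orientation, $e(Y)$ and $\sigma(Y)$ for its Euler characteristic and signature, and $\mu_n$ for the group of $n$-th roots of unity.

\begin{defn}
A \emph{real algebraic surface} $(X,\phi)$ is a connected smooth complex projective surface with an anti-holomorphic involution. A \emph{real symplectic manifold} $(X,\omega,\phi)$ is a symplectic manifold with an involution such that $\phi^*\omega=-\omega$. In both cases $\Fix(\phi)$ is the \emph{real locus}.
\end{defn}

\begin{defn}
A closed smooth four-manifold is \emph{completely decomposable} if it is diffeomorphic to a connected sum, possibly empty, of copies of $\CP^2$, $\CPb^2$ and $S^2\times S^2$. It is \emph{standard} if we also allow copies of $K3$ and $\overline{K3}$. It is \emph{irreducible} if, whenever it is written as a connected sum of two manifolds, one of them is a homotopy sphere.
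\end{defn}

None of these three properties depends on the orientation. The following surfaces will be our quotients.

\begin{defn}\label{defn:Fermat}
Let $\n=(n_1,\dots,n_r)$, with $r\geq3$ and $n_j\geq2$, and let $N=\lcm(n_1,\dots,n_r)$. We call $\n$ \emph{admissible} if its least common multiple is still $N$ after any two entries are deleted.

Fix distinct points $a_1,\dots,a_r\in\C$, and let $\Lambda$ be the space of complex polynomials of degree at most two. For admissible $\n$, put
\begin{align*}
V&=\{z\in\C^r \mid \text{there is } q\in\Lambda \text{ with } z_j^{n_j}=q(a_j)\text{ for all }j\},\\
W(\n)&=(V\setminus\{0\})/\C^*,
\end{align*}
where $\lambda\in\C^*$ multiplies $z_j$ by $\lambda^{N/n_j}$. We call $W(\n)$ a \emph{surface of Fermat type}. We also set
\[
D=\frac{n_1\cdots n_r}{N},\qquad s=\sum_j\Bigl(1-\frac1{n_j}\Bigr),\qquad t=\sum_j\Bigl(1-\frac1{n_j}\Bigr)^2.
\]
\end{defn}

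Proposition \ref{prop:Fermat} below shows that $W(\n)$ is smooth.

\begin{example}\label{ex:Fermat}
For $\n=(d,d,d,d)$ there is a single equation $\sum c_jz_j^d=0$, with all $c_j\neq0$. Thus $W(\n)$ is a smooth surface $S_d\subset\CP^3$ of degree $d$. Recall that all smooth surfaces of degree $d$ are diffeomorphic. Taking $r$ copies of $d$ gives a complete intersection of $r-3$ hypersurfaces of degree $d$, which is $\CP^2$ when $r=3$. If $k$ divides $d$, then $\n=(k,d,d,d)$ gives the $k$-fold cyclic cover of $\CP^2$ branched along a smooth curve of degree $d$.
\end{example}

\subsection{Real Structures and Smooth Quotients}\label{subsec:quotients}

A real algebraic surface in our sense is cut out by real equations. Indeed, if $A$ is very ample, then $A\otimes\overline{\phi^*A}$ carries an anti-linear involution covering $\phi$, and a basis of invariant sections gives an equivariant projective embedding. It is also a real symplectic manifold, by the symmetrization used in \cite{Rieser}: if $\omega$ is a K\"ahler form, then so is $\frac12(\omega-\phi^*\omega)$, and $\phi$ reverses its sign.

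Now let $\phi$ be an orientation-preserving involution of a compact oriented four-manifold $X$, possibly with boundary, whose fixed set is a surface. Squaring the normal coordinate in an invariant tubular neighborhood makes $X/\phi$ a smooth manifold, and the projection a smooth double branched cover, with local model $(p,m)\mapsto(p,m^2)$. A smooth structure with this property is unique up to diffeomorphism, by the uniqueness of invariant tubular neighborhoods; see \cite[Section 7]{HH}. We give $X/\phi$ the orientation \emph{induced} from $X$.

If $X$ is cut into invariant pieces along a hypersurface, we may choose the tubular neighborhood compatibly with the hypersurface. Then $X/\phi$ is obtained by gluing the quotients of the pieces. We will combine this with Cerf's theorem \cite{Cerf} that every diffeomorphism of $S^3$ extends over $B^4$.

\subsection{Main Results}

The first theorem is proved in Sections \ref{sec:construction} and \ref{sec:topology}, and the other three in Section \ref{sec:applications}.

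\begin{thm}[Realization]\label{thm:main}
For every admissible $\n$ there is a real algebraic surface $(X,\phi)$ such that
\begin{enumerate}
\item $X$ is simply connected,
\item $\Fix(\phi)$ is non-empty and connected, and
\item there is an orientation-preserving diffeomorphism $X/\phi\cong\overline{W(\n)}$.
\end{enumerate}
In particular, every smooth surface in $\CP^3$ is diffeomorphic to the quotient of a simply connected real algebraic surface by complex conjugation.
\end{thm}

Let $(X_d,\phi)$ denote the surface obtained from $\n=(d,d,d,d)$. The quotient of $X_4$ is $\overline{K3}$. The higher degrees settle the problem described above.

\begin{thm}[Exotic quotients]\label{thm:exotic}
For $d\geq5$, the manifold $X_d/\phi$ is irreducible and homeomorphic to a standard manifold, but it is not diffeomorphic to any standard manifold. For odd $d$ it is homeomorphic to a completely decomposable manifold. For example, $X_5/\phi$ is an exotic copy of $44\,\CP^2\#9\,\CPb^2$.
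\end{thm}

\begin{thm}\label{thm:many}
For every $m$ there are $m$ simply connected real algebraic surfaces, with non-empty connected real loci, whose quotients are irreducible, pairwise homeomorphic, and pairwise non-diffeomorphic.
\end{thm}

Akbulut also conjectured that the Seiberg--Witten invariants of the quotient vanish when $b^+\geq2$; see \cite[\S3.2]{DK}. That statement concerns the induced orientation, and we do not address it for algebraic surfaces. Our examples are detected by the invariants of the opposite orientation. For real symplectic manifolds, a separate and simpler argument shows that reversing the orientation is unnecessary. Let $E(2)_k$ be the result of a logarithmic transformation of multiplicity $k$ on an elliptic $K3$ surface.

\begin{thm}\label{thm:symplectic}
For every $k\geq1$ there is a closed simply connected real symplectic four-manifold whose real locus consists of two tori and whose quotient, with the induced orientation, is $E(2)_k$. After any sequence of real blow-ups, the quotient still has a non-zero Seiberg--Witten invariant and is not completely decomposable.
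\end{thm}

\section{Constructing the Real Surfaces}\label{sec:construction}

The construction has three steps. We begin with the local model for the real blow-up of a cyclic quotient singularity, and compute its orbit space. Next we describe $W(\n)$ as a branched cover of the symmetric square of $\CP^1$. Finally, we pull this cover back to $\CP^1\times\CP^1$, conjugate the second factor, and insert the local model at each singular point.

\subsection{Real Blow-up of a Cyclic Point}

Let $c$ be an anti-linear isometric involution of $\C^2$. In a suitable unitary basis, it is complex conjugation. Following \cite{Rieser}, consider the tautological bundle and its involution
\[
\mathcal{L}=\{(z,l)\in\C^2\times\CP^1\mid z\in l\},\qquad \tilde c(z,l)=(c(z),c(l)).
\]
Let $\mu_n$ act by scalar multiplication on $\C^2$ and on the fibers of $\mathcal L$. Put $\mathcal L_n=\mathcal L/\mu_n$, and let $\pi_n:\mathcal L_n\to\C^2/\mu_n$ be the projection.

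\begin{prop}\label{prop:local}
Let $n\geq1$.
\begin{enumerate}
\item $\mathcal L_n$ is a complex manifold, and $\pi_n$ is biholomorphic away from the zero section. The map $\tilde c$ descends to an anti-holomorphic involution of $\mathcal L_n$, whose fixed set meets the zero section in a circle.
\item Let $\Omega\subset\C^2$ be a compact neighborhood of $0$, invariant under $c$ and $\mu_n$. Suppose that $\partial\Omega$ is smooth, and that each ray from $0$ meets it once, transversally. Then $\pi_n^{-1}(\Omega/\mu_n)/\tilde c$ is diffeomorphic to $B^4$.
\end{enumerate}
\end{prop}

For $n=1$, the second statement is a form of the theorem of Kuiper and Massey. Quotients of real resolutions also appear in \cite{Finashin1}. We include a proof for all $n$.

\begin{proof}
The map $z\mapsto z^{\otimes n}$ identifies $\mathcal L_n$ with the line bundle $\mathcal L^{\otimes n}$. Since $c(\zeta z)=\bar\zeta c(z)$, the involution descends to an anti-linear isometry of this bundle. It covers the reflection of $\CP^1$ in an equator. This proves (1).

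For (2), write $\Omega=\{\rho z\mid |z|=1,\ 0\leq\rho\leq R(z)\}$, where $R$ is smooth, positive and invariant. Choose diffeomorphisms $[0,1]\to[0,R]$ which depend smoothly on the number $R$ and equal the identity near $0$. Applying them along the rays, we identify $\pi_n^{-1}(\Omega/\mu_n)$ equivariantly with the unit disk bundle $E$ of $\mathcal L^{\otimes n}$.

Divide $\CP^1$ into two polar disks $\Delta_\pm$ and a band $S^1\times[-1,1]$, on which the reflection is $(\theta,h)\mapsto(\theta,-h)$. Parallel transport for an invariant unitary connection identifies the part of $E$ over the band with $E|_{S^1}\times[-1,1]$. Over each point of $S^1$, the involution then acts on $D^2\times[-1,1]$ by $(w,h)\mapsto(\bar w,-h)$. This is a rotation through the angle $\pi$, and its quotient is a three-ball. After rounding corners, the quotient of this part of $E$ is therefore an orientable $B^3$-bundle over $S^1$, that is, $S^1\times B^3$.

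The parts of $E$ over $\Delta_+$ and $\Delta_-$ are exchanged. In the quotient they form a single two-handle $\Delta_+\times D^2$. Its attaching circle is the zero section over $\partial\Delta_+$, which crosses each sphere $\{\theta\}\times\partial B^3$ once, transversally. The two-handle thus cancels the one-handle of $S^1\times B^3$, and $E/\tilde c\cong B^4$.
\end{proof}

We record the familiar smooth case; compare \cite[\S3.2]{DK}.

\begin{cor}\label{cor:blowup}
Blowing up a real point of a real algebraic surface, or of a real symplectic four-manifold, does not change the diffeomorphism type of the quotient. Blowing up a pair of conjugate points adds a summand $\CPb^2$.
\end{cor}

\begin{proof}
In the first case we replace the ball $B^4/c$ by another ball, by Proposition \ref{prop:local} with $n=1$, and Cerf's theorem applies. In the second case the two blow-ups are identified in the quotient, away from the branch locus.
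\end{proof}

\subsection{Surfaces of Fermat Type}

Fix an admissible $\n$, and write $W=W(\n)$. The polynomial $q$ in Definition \ref{defn:Fermat} is determined by $z$, and $\lambda\in\C^*$ multiplies it by $\lambda^N$. We therefore have a map
\[
f:W\to\mathbb P(\Lambda)\cong\CP^2,\qquad [z]\mapsto[q].
\]
Let $\ell_j$ be the line $\{q(a_j)=0\}$. No three of these lines meet. The facts in the next proposition are well known.

\begin{prop}\label{prop:Fermat}
\begin{enumerate}
\item $W$ is a smooth, connected, simply connected projective surface, and $f$ is finite of degree $D$.
\item Let $w\in W$, let $I$ be the set of indices $j$ with $f(w)\in\ell_j$, and let $\lambda_j$ be any local equation of $\ell_j$. Near $w$, the surface $W$ is isomorphic over $\CP^2$ to
\begin{equation}\label{eq:localW}
\{(p,(z_j)_{j\in I})\mid z_j^{n_j}=\lambda_j(p)\text{ for }j\in I\}.
\end{equation}
\item There is a primitive ample class $H\in H^2(W;\Z)$ such that
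\begin{gather*}
K_W=N(s-3)H,\qquad K_W^2=D(s-3)^2,\\
e(W)=D\Bigl(3-2s+\frac{s^2-t}{2}\Bigr).
\end{gather*}
\end{enumerate}
\end{prop}

\begin{proof}
A point $z\in V\setminus\{0\}$ has at most two zero coordinates. Choose three indices which include those of the zero coordinates. The corresponding values $q(a_j)$ are linear coordinates on $\Lambda$, and each remaining $z_k$ is a root of a non-vanishing function of them. The three chosen $z_j$ are therefore local coordinates on $V$. Thus $V$ is a three-dimensional variety, defined by $r-3$ equations and smooth away from $0$.

The stabilizer of $z$ in $\C^*$ has order $N/\lcm\{n_k\mid z_k\neq0\}$, which is $1$ by admissibility. The weights are positive, so $W$ is a compact complex manifold and $V\setminus\{0\}\to W$ is a principal $\C^*$-bundle.

Over an open set in $\CP^2$ on which we have chosen a holomorphic representative $p\mapsto q_p\in\Lambda$, the surface $W$ is the quotient of
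\[
\{(p,z)\mid z_j^{n_j}=q_p(a_j)\text{ for all }j\}
\]
by a free action of $\mu_N$. Hence $f$ is finite of degree $D$, and $W$ is projective. Near a given point, the non-zero coordinates $z_k$ are holomorphic functions of $p$ and may be omitted. Changing a local equation of $\ell_j$ multiplies it by a unit, whose $n_j$-th root can be absorbed into $z_j$. This proves (2).

By a theorem of Hamm \cite{Hamm}, the link of an isolated complete intersection singularity of complex dimension $k$ is $(k-2)$-connected. So $V\setminus\{0\}$ is connected and simply connected. The homotopy sequence of the $\C^*$-bundle shows that the same holds for $W$, which completes (1). It also shows that $\pi_2(W)\to\pi_1(\C^*)$ is onto. Consequently the Chern class $H$ of the line bundle whose sections are the functions of weight one is primitive.

The pull-back of a line under $f$ has class $NH$, so $H$ is ample. By (2) and the ramification formula, $K_W$ is rationally the pull-back of $K_{\CP^2}+\sum(1-1/n_j)\ell_j$. Since $H^2(W;\Z)$ is torsion-free, this gives the formulas for $K_W$ and $K_W^2$. Finally, put $s_j=1-1/n_j$. The number of points in $f^{-1}(p)$ is the value at $p$ of
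\[
D\Bigl(1-\sum_j s_j\mathbf 1_{\ell_j}+\sum_{j<k}s_js_k\mathbf 1_{\ell_j\cap\ell_k}\Bigr).
\]
Additivity of the Euler characteristic gives $e(W)=D(3-2s+\sum_{j<k}s_js_k)$, as claimed.
\end{proof}

\subsection{Conjugating One Coordinate}

Let $\nu:\CP^1\times\CP^1\to\mathbb P(\Lambda)$ send $(x,y)$ to the polynomial with roots $x$ and $y$, where a root at infinity means a drop in degree. This is the quotient map for the exchange of the factors. It is branched along the conic $Q$ of polynomials with a double root, and
\begin{equation}\label{eq:pullback}
\nu^*\ell_j=\{x=a_j\}+\{y=a_j\}.
\end{equation}
Form the fiber product
\[
Z=\{(w,x,y)\in W\times\CP^1\times\CP^1\mid f(w)=\nu(x,y)\}.
\]
It carries the involution $\tau(w,x,y)=(w,y,x)$, and $Z/\tau=W$. The fixed set of $\tau$ maps homeomorphically onto $f^{-1}(Q)$. Since $W$ is connected and $\tau$ has a fixed point, $Z$ is connected.

Let $g:Z\to\CP^1\times\CP^1$ be the projection, which is finite of degree $D$. Let $S\subset Z$ be the finite set of points lying over $(a_1,a_1),\dots,(a_r,a_r)$. Every point of $S$ is fixed by $\tau$.

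\begin{lem}\label{lem:charts}
\begin{enumerate}
\item A point of $Z\setminus S$ over $(x,y)$ is a smooth point of $Z$. There are holomorphic coordinates $(u,v)$ centered there, and local coordinates on the two factors $\CP^1$, in which $g(u,v)=(u^k,v^l)$. Here $k=n_j$ if $x=a_j$, and $k=1$ if $x$ is none of the $a_j$. The exponent $l$ depends on $y$ in the same way.
\item Near a point of $S$ over $(a_j,a_j)$, put $n=n_j$. Then $Z$ is the quotient of a neighborhood of $0\in\C^2$ by the action $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$ of $\mu_n$, and
\[
g(u,v)=(a_j+u^n,a_j+v^n),\qquad \tau(u,v)=(v,u).
\]
The functions $uv$ and $u^n+v^n$ descend to local coordinates on $W$.
\item Away from $S$, the map $Z\to W$ is a smooth double branched cover.
\end{enumerate}
\end{lem}

\begin{proof}
We pull back the equations \eqref{eq:localW}. In case (1), for each $j$ at most one of the two curves in \eqref{eq:pullback} passes through $(x,y)$. After absorbing units, the equations become $z_j^{n_j}=x-a_j$ or $z_j^{n_j}=y-a_j$, with at most one of each kind. This gives (1).

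In case (2), put $\xi=x-a_j$ and $\eta=y-a_j$. Then $(\xi+\eta,\xi\eta)$ are local coordinates on $\mathbb P(\Lambda)$, and $\xi\eta$ is an equation of $\ell_j$. By \eqref{eq:localW}, the surface $W$ has local coordinates $(z,\xi+\eta)$, and $Z$ is given by $z^n=\xi\eta$. The involution exchanges $\xi$ and $\eta$ and fixes $z$. The substitution $(\xi,\eta,z)=(u^n,v^n,uv)$ gives (2).

A fixed point of $\tau$ outside $S$ lies over a point $(x,x)$ where $x$ is none of the $a_j$. There $f$ is unramified, so $Z\to W$ is locally isomorphic to $\nu$, which has the form $(p,m)\mapsto(p,m^2)$. At points not fixed by $\tau$, the map $\nu$ is a local isomorphism, and hence so is $Z\to W$. This gives (3).
\end{proof}

Let $\CPb^1$ denote $\CP^1$ with the conjugate complex structure.

\begin{prop}\label{prop:X}
There are a real algebraic surface $(X,\phi)$ and a continuous surjection $\Pi:X\to Z$ such that
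\begin{enumerate}
\item $\Pi\circ\phi=\tau\circ\Pi$,
\item $\Pi$ is an orientation-reversing diffeomorphism over $Z\setminus S$,
\item over a neighborhood of each point of $S$, the pair $(\Pi,\phi)$ is the pair $(\pi_n,\tilde c)$ of Proposition \ref{prop:local}, where $\C^2$ has coordinates $(u,\bar v)$, and
\item $g\circ\Pi:X\to\CP^1\times\CPb^1$ is holomorphic.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U=\CP^1\setminus\{a_1,\dots,a_r\}$ and $Z^\circ=g^{-1}(U\times U)$. Then $Z^\circ$ is dense in $Z$, and $g:Z^\circ\to U\times U$ is a covering map.

We give $Z\setminus S$ a new complex structure by declaring $(u,\bar v)$ to be holomorphic in each of the charts of Lemma \ref{lem:charts}. In every chart, $g$ becomes holomorphic as a map to $\CP^1\times\CPb^1$. The transition maps are therefore holomorphic over $Z^\circ$. They are smooth, so by density they are holomorphic everywhere. The exchange of the factors is anti-holomorphic on $\CP^1\times\CPb^1$. Hence $\tau$ is anti-holomorphic on $Z^\circ$, and then on all of $Z\setminus S$. The new complex structure has the same underlying smooth structure as the old one, and the opposite orientation.

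Near a point of $S$, put $w=\bar v$. The action of $\mu_n$ and the involution become
\[
\zeta\cdot(u,w)=(\zeta u,\zeta w),\qquad c(u,w)=(\bar w,\bar u).
\]
The action is now scalar, and $c$ is an anti-linear isometric involution. We may thus replace a neighborhood of the singular point in $\C^2/\mu_n$ by its preimage in $\mathcal L_n$, and extend $\tau$ by $\tilde c$.

Doing this at every point of $S$ gives a connected compact complex surface $X$, an anti-holomorphic involution $\phi$, and a map $\Pi$ satisfying (1)--(3). Property (4) holds because $u^n$ and $w^n$ are holomorphic functions on $\mathcal L_n$. By (4), $X$ has two algebraically independent meromorphic functions. A smooth compact surface with this property is projective \cite[Chapter IV]{BHPV}.
\end{proof}

\section{Topology of the Real Surface and its Quotient}\label{sec:topology}

Throughout this section, $(X,\phi)$ is the surface of Proposition \ref{prop:X}. We verify that it has the properties required by the following theorem.

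\begin{thm*}[Theorem \ref{thm:main}]
For every admissible $\n$ there is a simply connected real algebraic surface $(X,\phi)$, with non-empty connected real locus, such that $X/\phi\cong\overline{W(\n)}$.
\end{thm*}

\subsection{The Quotient and the Real Locus}

\begin{prop}\label{prop:quotient}
There is an orientation-preserving diffeomorphism $X/\phi\cong\overline W$.
\end{prop}

\begin{proof}
Let $p\in S$. In the notation of Lemma \ref{lem:charts}(2), consider
\[
F(u,v)=|uv|^2+|u^n+v^n|^2.
\]
This function is smooth, invariant under $\mu_n$ and $c$, and positive away from the origin. It is a sum of non-negative homogeneous functions of positive degree, so its radial derivative is also positive away from the origin. For small $\epsilon>0$, the set $\Omega=\{F\leq\epsilon\}$ therefore lies in the chart and satisfies the hypotheses of Proposition \ref{prop:local}(2).

Let $N_p=\Pi^{-1}(\Omega/\mu_n)\subset X$, and let $B_p$ be the image of $\Omega/\mu_n$ in $W$. By Proposition \ref{prop:local}, $N_p/\phi$ is a smooth four-ball. The set $B_p$ is a round ball in the coordinates $(uv,u^n+v^n)$ on $W$. We choose $\epsilon$ so small that the balls $B_p$ are disjoint.

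Let $X_0$ be the complement of the interiors of the $N_p$. By Proposition \ref{prop:X} and Lemma \ref{lem:charts}(3), the map
\[
X_0\longrightarrow W\setminus\bigcup_{p\in S}\operatorname{int}B_p
\]
is an orientation-reversing smooth double branched cover, with covering involution $\phi$. By Section \ref{subsec:quotients}, $X/\phi$ is obtained from $\overline W$ by removing finitely many disjoint smooth balls and gluing balls back in. Cerf's theorem completes the proof.
\end{proof}

\begin{lem}\label{lem:locus}
The real locus of $X$ is non-empty and connected.
\end{lem}

\begin{proof}
The set $\Fix(\tau)\cong f^{-1}(Q)$ is the support of an ample divisor on $W$, so it is non-empty and connected. The map $\Pi:\Fix(\phi)\to\Fix(\tau)$ is bijective away from $S$. By Proposition \ref{prop:local}(1), its fibers over $S$ are circles. It is thus a surjection of compact Hausdorff spaces with connected fibers and connected image, and $\Fix(\phi)$ is connected.
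\end{proof}

\subsection{Proof of the Realization Theorem}

It remains to compute the fundamental group.

\begin{prop}\label{prop:pi1}
The surface $X$ is simply connected.
\end{prop}

\begin{proof}
Identify $Z^\circ$ with its preimage in $X$, which is the complement of a complex curve. Let $\tilde X\to X$ be the universal cover, and let $\tilde Z^\circ\subset\tilde X$ be the preimage of $Z^\circ$. It is connected, since its complement has real codimension two. The composition
\[
\tilde Z^\circ\to Z^\circ\to U\times U
\]
is a covering of degree $D\cdot|\pi_1(X)|$, and $\pi_1(U\times U)$ acts transitively on its fiber.

Choose generators $\gamma_1,\dots,\gamma_r$ of $\pi_1(U)$, where $\gamma_j$ encircles $a_j$ and $\gamma_1\cdots\gamma_r=1$. Put $\alpha_j=(\gamma_j,1)$ and $\beta_j=(1,\gamma_j)$. We claim that $\alpha_j^{n_j}$ and $\alpha_j\beta_j^{-1}$ act trivially on the fiber. It suffices to represent each of them by a free loop all of whose lifts to $Z^\circ$ are closed and contractible in $X$.

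Represent $\alpha_j^{n_j}$ by $\theta\mapsto(a_j+\epsilon e^{in_j\theta},y_0)$, where $0\leq\theta\leq2\pi$, $y_0\in U$, and $\epsilon$ is small. Every lift lies in a chart of Lemma \ref{lem:charts}(1), where it has the form $(u_0e^{i\theta},0)$. It is closed and bounds a disk.

Represent $\alpha_j\beta_j^{-1}$ by $\theta\mapsto(a_j+\epsilon e^{i\theta},a_j+\epsilon e^{-i\theta})$. Every lift lies in a chart of Lemma \ref{lem:charts}(2), where it has the form
\[
(u,\bar v)=e^{i\theta/n}(u_0,\bar v_0),\qquad n=n_j.
\]
This path lies in a complex line through the origin, and it closes up in $\C^2/\mu_n$. In $X$, it is a circle in a fiber of the line bundle $\mathcal L_n$, so it bounds a disk. This proves the claim.

The action therefore factors through the quotient of $\pi_1(U\times U)$ by the relations $\alpha_j^{n_j}=1$ and $\alpha_j=\beta_j$. Every $\alpha_j$ commutes with every $\beta_k$, so this quotient is the abelian group
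\[
(\Z/n_1\oplus\dots\oplus\Z/n_r)/\langle(1,\dots,1)\rangle,
\]
which has order $D$. Transitivity gives $D\cdot|\pi_1(X)|\leq D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Properties (1), (2) and (3) are Proposition \ref{prop:pi1}, Lemma \ref{lem:locus} and Proposition \ref{prop:quotient}. The statement about surfaces in $\CP^3$ follows from Example \ref{ex:Fermat}.
\end{proof}

\section{Applications to Exotic Quotients}\label{sec:applications}

Theorem \ref{thm:main} lets us transfer the differential topology of algebraic surfaces to conjugation quotients. We will use the following known results. The first is due to Freedman \cite{Freedman}, together with the classification of indefinite unimodular forms. For the second, see Witten \cite{Witten} and Friedman and Morgan \cite{FM} for the basic classes, and Hamilton and Kotschick \cite{HK} for irreducibility.

\begin{thm}\label{thm:known}
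\begin{enumerate}
\item Closed simply connected oriented smooth four-manifolds with indefinite intersection forms are homeomorphic if the forms have the same rank, signature and parity.
\item Let $W$ be a simply connected smooth projective surface with $K_W$ ample and $p_g(W)>0$. Then $W$ is irreducible, and its Seiberg--Witten basic classes are exactly $\pm K_W$. In particular, an orientation-preserving diffeomorphism between two such surfaces preserves the canonical class up to sign.
\end{enumerate}
\end{thm}

\subsection{Hypersurfaces as Quotients}

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
We have $X_d/\phi\cong\overline{S_d}$, and
\[
K_{S_d}=(d-4)H,\quad b_2(S_d)=d^3-4d^2+6d-2,\quad \sigma(S_d)=-\tfrac13d(d^2-4).
\]
For $d\geq5$ the canonical class is ample and effective, so $S_d$ is irreducible. An irreducible standard manifold has at most one building block, and hence $b_2\leq22$. Since $b_2(S_d)\geq53$, the quotient is not standard.

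If $d$ is odd, the intersection form is odd and indefinite, so the quotient is homeomorphic to a connected sum of copies of $\CP^2$ and $\CPb^2$. For $d=5$ we have $b^+(S_5)=9$ and $b^-(S_5)=44$, and reversing the orientation gives the stated example.

If $d$ is even, $S_d$ is spin and $\sigma(S_d)=-16k$ with $k\geq1$. The inequality $2e+3\sigma=K^2>0$ gives $b_2\geq24k-2\geq22k$. So $S_d$ is homeomorphic to a connected sum of $k$ copies of $K3$ and some copies of $S^2\times S^2$.
\end{proof}

\begin{cor}
Complete decomposability of the quotient is not a birational invariant of simply connected real algebraic surfaces, even among those whose quotients have odd intersection form.
\end{cor}

\begin{proof}
Blow up a pair of conjugate points of $X_5$. By Corollary \ref{cor:blowup}, the new quotient is $\overline{S_5\#\CP^2}$. Mandelbaum and Moishezon \cite{MM} proved that $S_d\#\CP^2$ is completely decomposable for every $d$.
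\end{proof}

\begin{rem}
A vanishing cycle in $S_d$ is a sphere of square $-2$, which becomes a sphere of square $+2$ in $X_d/\phi$. For $d\geq4$, the Seiberg--Witten invariants of $X_d/\phi$ therefore vanish in the induced orientation, although they do not vanish in the opposite one.
\end{rem}

\begin{rem}
The following computation is not used in the proofs, but it gives an independent check of Proposition \ref{prop:quotient}. For $\n=(d,d,d,d)$, the set $S$ has $4d^2$ points, and each is replaced by a sphere of square $-d$. Counting the points in the fibers of $g$, and applying the ramification formula, we find
\begin{align*}
e(X_d)&=4d(d-2)^2+4d(d-1)+4d^2=4d(d^2-2d+3),\\
K_{X_d}^2&=8d(d-2)^2-4d^2\cdot\frac{(d-2)^2}{d}=4d(d-2)^2.
\end{align*}
Noether's formula then gives $p_g(X_d)=\frac13d(2d^2-6d+7)-1$. This is $b^-(S_d)$, in agreement with the general identity $b^+(X/\phi)=p_g(X)$. Table \ref{table:invariants} lists the first cases.
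\end{rem}

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\centering
\begin{tabular}{|l|cccc|}
\hline
$d$ & 4 & 5 & 6 & 7\\ \hline
$K_{X_d}^2$ & 64 & 180 & 384 & 700\\
$e(X_d)$ & 176 & 360 & 648 & 1064\\
$e(\Fix(\phi))$ & $-128$ & $-250$ & $-432$ & $-686$\\
$b^+(X_d/\phi)$ & 19 & 44 & 85 & 146\\
$b^-(X_d/\phi)$ & 3 & 9 & 21 & 41\\ \hline
\end{tabular}
\medskip
\caption{The surfaces $X_d$ and their quotients.}\label{table:invariants}
\end{table}

\subsection{Many Smooth Structures on One Quotient}

We distinguish homeomorphic surfaces by the divisibility of the canonical class, as Salvetti \cite{Salvetti} did for iterated covers of the plane. The next lemma supplies suitable surfaces of Fermat type.

\begin{lem}\label{lem:exponents}
For every $m$ there are admissible tuples $\n_1,\dots,\n_m$ of powers of two which share the same values of $D$, $s$ and $t$, and such that $16(s-3)$ is a positive integer and $N(\n_k)=2^{3k+4}$.
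\end{lem}

\begin{proof}
Encode a tuple of powers of two by the polynomial $A(T)=\sum_{j\geq1}m_jT^j$, where $m_j$ is the number of entries equal to $2^j$. The tuple is admissible if the leading coefficient of $A$ is at least $3$, and
\begin{align*}
N&=2^{\deg A}, & s&=A(1)-A(\tfrac12),\\
D&=2^{A'(1)-\deg A}, & t&=A(1)-2A(\tfrac12)+A(\tfrac14).
\end{align*}
Let $P(T)=(T-1)(2T-1)(4T-1)$. Its leading coefficient is $8$, and $P'(1)=3$.

For $1\leq k\leq m$, we choose an integer polynomial $R_k=\sum_{j=0}^{3k}\rho_jT^j$ as follows. The coefficient of $T^{j+3}$ in $PR_k$ is $8\rho_j$ plus a combination of $\rho_{j+1}$, $\rho_{j+2}$ and $\rho_{j+3}$. Set $\rho_{3k}=1$, and choose $\rho_{3k-1},\dots,\rho_1$ in turn so that the coefficients of $PR_k$ in degrees $4,\dots,3k+3$ are positive. Then choose $\rho_0$, which does not affect these coefficients, so that $R_k(1)=k$. Now put
\[
A_k(T)=C(T+T^2+T^3+T^4)+T\,P(T)R_k(T),
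\]
where the positive integer $C$ is so large that $A_1,\dots,A_m$ have non-negative coefficients.

The polynomial $A_k$ has no constant term, degree $3k+4$, and leading coefficient $8$. Its values at $1$, $\frac12$ and $\frac14$ do not depend on $k$. Neither does
\[
A_k'(1)-\deg A_k=(10C+3k)-(3k+4).
\]
So $D$, $s$ and $t$ are independent of $k$. Finally, $16(s-3)=49C-48>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Let $W_k=W(\n_k)$, with $\n_k$ as in Lemma \ref{lem:exponents}. By Theorem \ref{thm:main}, it is enough to show that the $W_k$ are irreducible, pairwise homeomorphic and pairwise non-diffeomorphic.

By Proposition \ref{prop:Fermat}, the $W_k$ have the same values of $e$ and $K^2$, and $K_{W_k}$ is ample with divisibility $2^{3k}\cdot16(s-3)$. These divisibilities are even and distinct. A coordinate $z_j$ with $n_j=N$ has weight one, so $H$ is effective and $p_g(W_k)>0$. Hence each $W_k$ is irreducible. Since $t<s$ and $s>3$, the common signature is
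\[
\sigma=\tfrac13(K^2-2e)=\tfrac13D(3-2s+t)<0.
\]
The intersection forms are thus even and indefinite, with the same rank and signature, and the $W_k$ are homeomorphic. A diffeomorphism between two of them would preserve the orientation, because $\sigma\neq0$. By Theorem \ref{thm:known}(2), it would also preserve the divisibility of the canonical class, which is impossible.
\end{proof}

\subsection{Quotients of Real Symplectic Manifolds}

The last construction is Gompf's symplectic sum \cite{Gompf} of a manifold with its conjugate, with the gluing chosen so as to control the quotient. We recall two facts from \cite[\S\S3.3, 8.3]{GS}. Let $E(2)$ be an elliptic $K3$ surface with a section and a cusp fiber. If we remove a neighborhood of a regular fiber, and glue in $T^2\times D^2$ so that $\partial D^2$ winds $k\geq1$ times around the removed fiber, then the result is diffeomorphic to the K\"ahler surface $E(2)_k$. For odd $k$, these surfaces are homeomorphic to $K3$ and pairwise non-diffeomorphic. Theorem \ref{thm:symplectic} therefore gives infinitely many smooth structures on one quotient.

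\begin{proof}[Proof of Theorem \ref{thm:symplectic}]
Scale a K\"ahler form $\omega$ on $E(2)$ so that the fibers have area one. By the symplectic neighborhood theorem, a punctured neighborhood of a regular fiber has coordinates $a,b,\theta\in\R/\Z$ and $\rho>0$ in which
\[
\omega=da\wedge db+d\rho\wedge d\theta.
\]
Here $\theta$ is the angle around the fiber. Fix small numbers $0<\delta<\rho_0$, and set
\[
h=\rho-\rho_0,\qquad b'=b-kh,\qquad \theta'=\theta-ka.
\]
Then $\omega=da\wedge db'+dh\wedge d\theta'$. Hence
\[
\iota(a,b',\theta',h)=(-a,b',\theta',-h)
\]
is an anti-symplectic involution of the collar $\{|h|<\delta\}$, which exchanges its two ends.

Take two copies of $E(2)\setminus\{h\leq-\delta\}$, with the forms $\omega$ and $-\omega$, and identify their collars by $\iota$. This gives a closed symplectic manifold $X$. Exchanging the copies defines a real structure $\phi$, which equals $\iota$ on the collar. Its fixed set consists of the two tori $\{h=0,\ 2a=0\}$. The complement of a regular fiber in $E(2)$ is simply connected, because the section provides a disk bounded by the meridian. By van Kampen's theorem, $X$ is simply connected.

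The quotient of the annulus $\{(a,h)\mid |h|\leq\delta/2\}$ by $(a,h)\mapsto(-a,-h)$ is a disk. So $X/\phi$ is obtained from $E(2)\setminus\{h<\delta/2\}$ by gluing in $T^2\times D^2$, with $\partial D^2$ running once along $a$ while $b'$ and $\theta'$ stay fixed. Along this curve, $\theta$ increases by $k$. It follows that $X/\phi\cong E(2)_k$, with its complex orientation.

By Corollary \ref{cor:blowup}, any sequence of real blow-ups changes the quotient to $E(2)_k\#j\CPb^2$ for some $j\geq0$. This is a K\"ahler surface with $b^+=3$, so it has a non-zero Seiberg--Witten invariant \cite{Witten}. A completely decomposable manifold with $b^+=3$ is a connected sum of two manifolds with $b^+>0$, and all of its Seiberg--Witten invariants vanish \cite{Witten}. Hence the quotient is not completely decomposable.
\end{proof}

\end{document}
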